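# Weak Solutions of the Compressible Navier–Stokes Equations Below the Exponent 3/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any $\gamma>4/3$ and any datum of finite energy, we construct a global finite-energy weak solution of the three-dimensional isentropic Navier–Stokes equations. This lowers the exponent $3/2$ of Feireisl, Novotný and Petzeltová and covers diatomic gases. For $1\le\gamma\le 1+\frac1{300}$, we show that finite-energy weak solutions are neither unique nor stable under weak limits. The second result carries the Lagrangian displacement method of Giardi and Székelyhidi from ideal MHD to a viscous gas. The first turns the obstruction met by that method into an a priori estimate.

## 1. Introduction

We consider a viscous barotropic gas in three dimensions. Its *density* $\rho\ge0$ is carried by its *velocity* $u$, and its *momentum* $m=\rho u$ is driven by pressure and viscosity:
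$$
\begin{cases}\partial_t\rho+\operatorname{div}(\rho u)=0,\\ \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}\mathbb S(u).\end{cases}\tag{1.1}
$$
Here $p(\rho)=\rho^\gamma$ and $\mathbb S(u)=\mu(\nabla u+\nabla u^\top)+\mu'(\operatorname{div}u)I$, with $\mu>0$ and $2\mu+3\mu'\ge0$. The gas fills either a bounded $C^3$ domain $\Omega$, with $u=0$ on $\partial\Omega$, or the torus $\Omega=\mathbb T^3=\mathbb R^3/\mathbb Z^3$. The energy and the dissipation are
$$
\mathcal E=\int_\Omega\frac{|m|^2}{2\rho}+P(\rho),\qquad \mathcal D=\int_\Omega\mathbb S(u):\nabla u,
$$
where $P(\rho)=\rho^\gamma/(\gamma-1)$, or $P(\rho)=\rho\log\rho-\rho+1$ if $\gamma=1$. Finite energy includes the requirement that $m=0$ where $\rho=0$.

A *weak solution* is a distributional solution of (1.1) with bounded energy and $u\in L^2_{loc}([0,\infty);H^1)$, such that $(\rho,m)$ is weakly continuous in time and
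$$
\partial_tb(\rho)+\operatorname{div}(b(\rho)u)+(\rho b'(\rho)-b(\rho))\operatorname{div}u=0\tag{1.2}
$$
for all $b\in C^1[0,\infty)$ with $b'$ compactly supported. On a bounded domain, (1.2) and the continuity equation are required in $\mathbb R^3$ after extension by zero. It is a *finite-energy weak solution* if also
$$
\mathcal E(t)+\int_0^t\mathcal D\le\mathcal E(0)\qquad\text{for all }t\ge0.\tag{1.3}
$$

**Theorem 1.1 (Main Theorem).** *Let $\gamma>4/3$ and let $\Omega\subset\mathbb R^3$ be a bounded $C^3$ domain. Every datum $(\rho_0,m_0)$ of finite energy has a global finite-energy weak solution.*

**Theorem 1.2 (Flexibility).** *Let $1\le\gamma\le1+\frac1{300}$ and $\Omega=\mathbb T^3$.*

1. *For every $\varepsilon>0$ there is a datum with $\rho_0\ge\frac12$ and $\|\rho_0-1\|_{L^{4/3}}+\int|m_0|^2/\rho_0\le\varepsilon$ which has two distinct global finite-energy weak solutions. Both satisfy (1.3) with equality.*
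2. *There are global finite-energy weak solutions $(\rho_n,u_n)$ with bounded energies which converge in $L^{4/3}\times H^1$, uniformly in time, to a smooth pair that does not solve (1.1).*
3. *Every smooth datum with $\rho_0>0$ has a global weak solution.*

We do not claim (1.3) in part 3. The range $1+\frac1{300}<\gamma\le\frac43$ is left open.

### 1.1. Context

Kinetic theory gives $\gamma=5/3$ for monatomic gases and $\gamma=7/5$ for diatomic gases such as air. The classical existence theory needs $\gamma>3/2$, because it controls the convective term through $\int\rho|u|^2\le\|\rho\|_{L^{3/2}}\|u\|_{L^6}^2$.

The energy alone cannot do better. Take a parcel of mass $V^{-2}$, speed $V\gg1$ and radius $r$ slightly below $V^{-2}$. Its kinetic energy is of order one, and its dissipation $V^2r$ is small. Its internal energy is about $V^{4\gamma-6}$, which is small when $\gamma<3/2$. The question is whether the equations permit such parcels. Our theorems show that they do for $\gamma$ near $1$ and do not for $\gamma>4/3$.

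### 1.2. Overview of the Literature

Lions [L] proved existence for $\gamma\ge9/5$, and Feireisl, Novotný and Petzeltová [FNP] reached $\gamma>3/2$. To our knowledge, this has remained the best range for general data in three dimensions.

Smaller exponents have been treated under spherical symmetry by Jiang and Zhang [JZ], and for steady flows by Frehse, Steinhauer and Weigant [FSW] and Plotnikov and Weigant [PW]. For the general evolution problem, Hu and Wu [HW] bounded the dimension of the set where kinetic energy may concentrate. Abbatiello, Feireisl and Novotný [AFN] constructed generalised solutions with a defect measure in the momentum equation.

Convex integration has been applied to compressible models with fractional viscosity by Li, Qu, Zeng and Zhang [LQZZ] and by Li and Qu [LQ], and to the inviscid system by Mao and Qu [MQ], among others. We know of no earlier construction of this kind for (1.1) with $u\in L^2H^1$ and (1.3).

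Our starting point is the work of Giardi and Székelyhidi [GS] on ideal MHD, continued in [GS2]. It builds on the topology-preserving method of Enciso, Peñafiel-Tomás and Peralta-Salas, see [EPP]. The other main source is Serre's compensated integrability [S], which gives $\rho\in L^{\gamma+1/3}_{t,x}$ for the Euler equations. That argument needs a positive stress tensor, and viscosity destroys positivity.

### 1.3. Overview of the Construction

This subsection is heuristic.

**Partial Relaxation and Displacements.** In [GS] the transport equation is always solved exactly, and only the momentum equation carries an error. Perturbations are displacements of the Lagrangian map which oscillate quickly in time. A force with zero time average is absorbed by a second, linear displacement, following Giri and Radu [GR].

We use this scheme with the density in place of the magnetic field. Our first displacement compresses a little mass into the parcels of Subsection 1.1 and shakes them, so that their momentum flux replaces the Reynolds stress. Time correctors and moving concentrated blocks also appear in [BV, BCK].

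**Confinement.** A gas supports no tension, so the Reynolds stress must stay positive. Holding a parcel together takes a force $p(\rho)r^2\approx V^{4(\gamma-1)}$. We pass this force to a larger ball through a positive stress, and absorb it there with the second displacement. This works when $\gamma-1$ is small.

**The Obstruction.** Positive stresses are dual to displacements which are gradients of convex functions. Serre tests the Euler equations with $\nabla_{t,x}\Theta$, where $\Theta$ solves a Monge–Ampère equation. For (1.1) this fails, because $\nabla_x^2\Theta$ is only a measure and $\mathbb S(u)$ is only in $L^2$.

We regularise $\Theta$ by displacing its base point. This gives $\nabla_x^2\Theta\le\Lambda I$ and keeps the Monge–Ampère inequality wherever that bound is strict. The viscous term then costs $\Lambda^{1/2}$, and half of Serre's gain survives. The condition $\gamma+\frac16>\frac32$ is exactly $\gamma>\frac43$.

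### 1.4. Subsolutions and Key Propositions

For smooth $\rho>0$ and $m$, put $u=m/\rho$ and
$$
\mathcal N(\rho,m)=\partial_tm+\operatorname{div}\big(m\otimes u+p(\rho)I-\mathbb S(u)\big).
$$
A *subsolution* on $[0,\infty)\times\mathbb T^3$ consists of such a pair and a continuous symmetric tensor $R$ with
$$
\partial_t\rho+\operatorname{div}m=0,\qquad\mathcal N(\rho,m)+\operatorname{div}R=0.
$$

**Proposition 1.3 (Iterative Proposition).** *Let $1\le\gamma\le1+\frac1{300}$, let $(\rho,m,R)$ be a subsolution, and let $J\subset(0,\infty)$ be a bounded open interval. Let $Q\ge0$ be a continuous symmetric tensor with compact support in $J\times\mathbb T^3$. For every $\eta>0$ there is a subsolution $(\rho',m',R')$, equal to the given one for $t\notin J$, such that at all times*
$$
\rho'\ge\rho-\eta,\qquad\|\rho'-\rho\|_{L^{4/3}}+\|u'-u\|_{H^1}\le\eta,\tag{1.4}
$$
$$
R'\ge R-Q-\eta I,\qquad\|R'-R+Q\|_{L^1}\le\eta,\tag{1.5}
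$$
$$
\Big|\int\rho'|u'|^2-\rho|u|^2-\operatorname{tr}Q\,dx\Big|\le\eta.\tag{1.6}
$$

**Proposition 1.4 (Pressure Estimate).** *Let $O'\Subset O\subset\mathbb R^{1+3}$ be bounded open sets and let $p\ge0$ be non-decreasing. Suppose that $(\rho,u)$ solves (1.1) in $O$ in distributions, with $\int_O\rho+\rho|u|^2+p(\rho)+|\nabla u|^2\le M$. Then*
$$
p(\lambda)\,\big|\{\rho>\lambda\}\cap O'\big|\le C\lambda^{-1/6}\qquad\text{for }\lambda\ge1,\tag{1.7}
$$
*where $C$ depends only on $O,O',M,\mu,\mu'$.*

**Flowchart of the Proofs.**

- Section 2 proves Proposition 1.3.
- Section 3, which is logically independent of it, proves Proposition 1.4.
- Section 4 deduces the two theorems, using the published results stated in Appendix A.

### 1.5. Parameters

Section 2 has one large parameter, the speed $V$. The parcel radius, drift speed, confining force and spreading length are
$$
r=V^{-2-1/400},\qquad U=V^{1/4},\qquad F=V^{1/60},\qquad L=V^{-1/58}.
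$$
For $\gamma\le1+\frac1{300}$, as $V\to\infty$,
$$
FL\to0,\qquad FL^{-13}/U\to0,\qquad V^{-2\gamma}r^{2-3\gamma}/F\to0.\tag{1.8}
$$
Indeed, $\frac1{60}+\frac{13}{58}<\frac14$ and $4(\gamma-1)+\frac{3\gamma-2}{400}<\frac1{60}$.

## 2. Displacement Stage

The tensor $Q$ is a uniform limit of finite sums of tensors $b^2e\otimes e$, with $b\in C_c^\infty(J\times\mathbb T^3)$ and constant unit vectors $e$. To see this, freeze $Q$ on a fine partition $\sum\zeta_i^2=1$ and diagonalise. Since (1.4)–(1.6) add up under successive applications, we may assume $Q=b^2e\otimes e$.

Constants below are independent of $V$. The symbol $o(1)$ refers to $V\to\infty$ and is uniform in $t\in J$. Fix $\chi_0,\dots,\chi_3\in C_c^\infty(J;[0,1])$, with $\chi_0=1$ on the time support of $b$ and $\chi_{i+1}=1$ on $\operatorname{supp}\chi_i$.

### 2.1. The Parcels

For $c\in\mathbb T^3$ and $\theta\in\mathbb R/2\pi\mathbb Z$, set
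$$
\Gamma(t,c,\theta)=c+\sqrt2\,\ell\,b(t,c)\,e\sin\theta.
$$
For small $\ell$ this is a diffeomorphism in $c$. A smooth $f(t,c,\theta)$ therefore defines a smooth $\langle f\rangle(t,x)$ by
$$
\int\langle f\rangle\varphi\,dx=\frac1{2\pi}\iint f\,\varphi(\Gamma)\,dc\,d\theta.
$$
Let $Q_\ell=\langle2b^2\cos^2\theta\rangle\,e\otimes e$. Integration by parts in $\theta$ gives
$$
\operatorname{div}Q_\ell=\langle\ell^{-2}\partial_\theta^2\Gamma\rangle.\tag{2.1}
$$
Fix $\ell$ so that $|Q_\ell-Q|\le\eta/2$ and $|\Gamma-c|\le1/2$.

By slightly perturbing a fine grid, choose points $(c_j,\theta_j)$, $j=1,\dots,N$, with $c_j-c_k\notin[-1,1]e+\mathbb Z^3$ for $j\ne k$ and
$$
\Big|\frac2N\sum_jb^2(t,c_j+c)\cos^2(\theta_j+\theta)-\int b^2(t,x)\,dx\Big|\le\frac\eta2\quad\text{for all }t,c,\theta.\tag{2.2}
$$
The vector $\alpha=(1,2^{1/3},2^{2/3})$ satisfies $|\alpha\cdot k|\ge C^{-1}|k|^{-2}$ on $\mathbb Z^3\setminus\{0\}$, since the algebraic norm of $\alpha\cdot k$ is a non-zero integer. Put
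$$
\omega_j(t)=(c_j+U\alpha t,\ \theta_j+Vt/\ell),\qquad z_j(t)=\Gamma(t,\omega_j(t)).
$$
There is $r_0\in(0,\frac14)$, independent of $V$, such that the balls $B_{r_0}(z_j(t))$ are disjoint at every time. Moreover
$$
\dot z_j=\tfrac V\ell\,\partial_\theta\Gamma+O(U),\qquad\ddot z_j=\tfrac{V^2}{\ell^2}\,\partial_\theta^2\Gamma+O(UV).\tag{2.3}
$$

Let $\psi$ be the multiple of $\exp(-1/(1-|y|^2))1_{|y|<1}$ with integral one. Define the mass, radius and density scale of a parcel by
$$
\kappa=\frac1{NV^2},\qquad a(t)=\chi_0r+(1-\chi_0)r_0,\qquad h=\frac\kappa{a^3}.
$$
We push the mass $\kappa\psi\,dy$ forward by $X_j(t,y)=z_j(t)+a(t)y$. This gives
$$
\rho_j=h\,\psi\Big(\frac{x-z_j}a\Big),\qquad w_j=\dot z_j+\dot a\,\frac{x-z_j}a,\qquad m_j=\rho_jw_j,
$$
and
$$
\partial_t\rho_j+\operatorname{div}m_j=0,\qquad\partial_tm_j+\operatorname{div}(m_j\otimes w_j)=\rho_j\Big(\ddot z_j+\ddot a\,\frac{x-z_j}a\Big).\tag{2.4}
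$$
Let $(\rho_j^0,m_j^0)$ be obtained in the same way from the undisplaced map $c_j+U\alpha t+r_0y$. It equals $(\rho_j,m_j)$ outside $\operatorname{supp}\chi_0$. The fields $\rho_j^0$, $m_j^0$ and $\partial_tm_j^0$ are $O(\kappa U^2)=o(1)$ in $C^2_x$.

### 2.2. Spreading a Force

**Lemma 2.1.** *There are a smooth matrix kernel $M$ with $\int M=I$ and a smooth scalar kernel $\Pi$, both supported in the unit ball, with the following property. Put $M_L=L^{-3}M(\cdot/L)$ and $\Pi_L=L^{-2}\Pi(\cdot/L)$. For every continuous vector field $f$ and continuous function $n\ge|f|$, there is a continuous symmetric $Z\ge0$ with*
$$
\operatorname{div}Z=-f+M_L*f+\nabla\Pi_L*n,\qquad\int\operatorname{tr}Z\,dx\le CL\int n\,dx.
$$

*Proof.* Take $\zeta\in C_c^\infty([0,1);[0,1])$ equal to one near zero. Write $\zeta_L=\zeta(\cdot/L)$ and $\hat y=y/|y|$, and set
$$
Z(x)=\frac3{4\pi}\int\big(n(x-y)-f(x-y)\cdot\hat y\big)\frac{\hat y\otimes\hat y}{|y|^2}\,\zeta_L(|y|)\,dy.
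$$
Positivity and the trace bound are immediate. For a function $\beta$ on the sphere,
$$
\operatorname{div}\Big(\beta(\hat y)\frac{\hat y\otimes\hat y}{|y|^2}\zeta_L\Big)=\Big(\int_{S^2}\beta\,\hat y\Big)\delta_0+\beta(\hat y)\frac{\hat y}{|y|^2}\zeta_L'.
$$
Since $\int_{S^2}\hat y\otimes\hat y=\frac{4\pi}3I$, the formula holds with
$$
M(y)=-\frac3{4\pi}\frac{\zeta'(|y|)}{|y|^2}\,\hat y\otimes\hat y,\qquad\Pi(y)=-\frac3{4\pi}\int_{|y|}^\infty\frac{\zeta'(s)}{s^2}\,ds.\qquad\square
$$

### 2.3. The Corrector

After spreading, the total force of the parcels will be
$$
g(t,x)=\frac1N\sum_jH(t,x,\omega_j(t)),
$$
where
$$
H(t,x,c,\theta)=M_L(x-\Gamma)\,\ell^{-2}\partial_\theta^2\Gamma+NF\chi_1\nabla\Pi_L(x-\Gamma).
$$
Let $\bar H$ be the mean of $H$ in $(c,\theta)$. By (2.1), $\|\Pi_L\|_{L^1}\le CL$ and (1.8),
$$
\bar H=M_L*\operatorname{div}Q_\ell+NF\chi_1\,\Pi_L*\nabla\langle1\rangle=\operatorname{div}Q_\ell+o(1)\quad\text{in }C^0.\tag{2.5}
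$$

**Lemma 2.2.** *The displacement $\Xi=-\chi_2(t)\int_0^t\int_0^{t'}(g-\bar H)$ satisfies $\Xi,\partial_t\Xi=o(1)$ in $C^3_x$, and $\partial_t^2\Xi=-g+\operatorname{div}Q_\ell+o(1)$ in $C^0$.*

*Proof.* Derivatives of $H$ of order $k$, in any variables, are bounded by $CFL^{-3-k}$. Write
$$
H-\bar H=\partial_\theta H_1+\alpha\cdot\nabla_cH_2,
$$
where the second term is the $\theta$-mean of $H-\bar H$. Solving for $H_2$ by Fourier series costs at most six derivatives, because $\sum|k|^{2-6}<\infty$. Hence $H_1$ and $H_2$ are bounded in $C^4$ by $CFL^{-13}$. Along $\omega_j(t)$,
$$
H-\bar H=\frac\ell V\Big(\frac d{dt}H_1-\partial_tH_1-U\alpha\cdot\nabla_cH_1\Big)+\frac1U\Big(\frac d{dt}H_2-\partial_tH_2\Big).
$$
Thus $\|\int_0^t(g-\bar H)\|_{C^3_x}\le CFL^{-13}/U=o(1)$. The claim follows from (2.5), since $\chi_2=1$ on the time support of $g-\bar H$. $\square$

### 2.4. Estimates on the Perturbation

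Define
$$
\tilde\rho=\rho-\sum_j\rho_j^0-\operatorname{div}\Xi,\qquad\tilde m=m-\sum_jm_j^0+\partial_t\Xi+d(t),
$$
$$
\rho'=\tilde\rho+\sum_j\rho_j,\qquad m'=\tilde m+\sum_jm_j.
$$
The spatially constant vector $d(t)$ is chosen so that $\int m'=\int m$. It is $o(1)$, because $\kappa V\to0$.

The continuity equation holds exactly, and $(\rho',m')=(\rho,m)$ outside $\operatorname{supp}\chi_2$. Moreover $(\tilde\rho,\tilde m)\to(\rho,m)$ in $C^2_x$. In particular $\rho'\ge\rho-o(1)$.

Put $\tilde u=\tilde m/\tilde\rho$ and $v_j=\frac{\rho_j}{\tilde\rho+\rho_j}(w_j-\tilde u)$. Since the parcels are disjoint,
$$
u'=\tilde u+\sum_jv_j,\qquad m'\otimes u'=\tilde m\otimes\tilde u+\sum_j\big[m_j\otimes w_j-\tilde\rho\,v_j\otimes(w_j-\tilde u)\big].\tag{2.6}
$$
By (2.4), $\mathcal N(\rho',m')=\mathcal N(\tilde\rho,\tilde m)+\sum_jf_j$, where $f_j$ is supported in $\overline B_a(z_j)$ and equals
$$
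\rho_j\Big(\ddot z_j+\ddot a\,\frac{x-z_j}a\Big)+\operatorname{div}\Big[\big(p(\tilde\rho+\rho_j)-p(\tilde\rho)\big)I-\tilde\rho\,v_j\otimes(w_j-\tilde u)-\mathbb S(v_j)\Big].
$$

**Lemma 2.3.** *For large $V$, (1.4) and (1.6) hold, and*
$$
\int f_j=\kappa\ddot z_j,\qquad\|f_j\|_{L^1}\le F,\qquad a\|f_j\|_{L^1}\le\frac CV,\qquad\|(1-\chi_1)f_j\|_{C^0}=o(1).\tag{2.7}
$$

*Proof.* At each time one of two cases occurs. On the time support of $b$ we have $a=r$ and $|w_j|\le CV$, and we set $W=V$. Off it we have $\ddot z_j=0$ and $|w_j|\le CU$, and we set $W=U$. Write $h_*=\min\{h,1\}$. Then $a^kh_*\le\kappa^{k/3}$ for $k=1,2,3$, so in both cases
$$
W^2ah_*\le CV^{-1/400}.\tag{2.8}
$$

For every $\epsilon>0$, our choice of $\psi$ gives $|\nabla^k\rho_j|\le C_\epsilon a^{-k}h^\epsilon\rho_j^{1-\epsilon}$. Since $h\le V^5$, differentiating the quotient in $v_j$ yields
$$
|\nabla^kv_j|\le CV^{1/1000}Wa^{-k}h_*,\qquad k=0,1,2.\tag{2.9}
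$$
Thus $\|v_j\|_{H^1}^2\le CV^{1/500-1/400}=o(1)$. Also $\int\rho_j^{4/3}\le C\kappa^{4/3}r^{-1}=o(1)$. This proves (1.4).

By (2.8) and (2.9), the tensor $\tilde\rho\,v_j\otimes(w_j-\tilde u)$ is $o(1)$ in $L^1$. Moreover $\int\rho_j|w_j|^2=\kappa|\dot z_j|^2+O(\kappa)$. Now (1.6) follows from (2.6), (2.3) and (2.2).

The first identity in (2.7) holds because $\psi$ is even. Estimating the terms of $f_j$ gives
$$
\|f_j\|_{L^1}\le C\Big[\kappa(1+|\ddot z_j|)+a^2(h+h^\gamma)+V^{1/1000}(W^2a^2+Wa)h_*\Big].
$$
The first and last terms are bounded. The middle term is at most $CV^{-2\gamma}r^{2-3\gamma}=o(F)$. This proves the second claim.

If $a=r$, then $a\|f_j\|_{L^1}\le rF\le1/V$. In the other case,
$$
a\|f_j\|_{L^1}\le C\big[\kappa V^{5(\gamma-1)}+V^{1/1000}(U^2\kappa+U\kappa^{2/3})\big]\le C/V.
$$
Finally, where $\chi_1<1$ we have $a=r_0$ and $h\le C\kappa$, so $|f_j|\le CV^{1/1000}U^2\kappa=o(1)$. $\square$

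### 2.5. Reynolds Stress

Apply Lemma 2.1 to $\chi_1f_j$ and
$$
n_j=\chi_1\Big[|f_j|+\big(F-\|f_j\|_{L^1}\big)\,r^{-3}\psi\Big(\frac{x-z_j}r\Big)\Big].
$$
Let $Z\ge0$ be the sum of the resulting tensors. Since $\int n_j=F\chi_1$, we have $\int\operatorname{tr}Z\le CFL=o(1)$.

By (2.7), replacing $\chi_1f_j$ and $n_j$ by point masses at $z_j$ changes the two convolutions by $O(L^{-4}/V)$. Inserting (2.3) changes them by a further $O(L^{-3}U/V)$. Hence
$$
\operatorname{div}Z=-\sum_jf_j+g+o(1)\quad\text{in }C^0.
$$
Also $\mathcal N(\tilde\rho,\tilde m)=-\operatorname{div}R+\partial_t^2\Xi+\dot d+o(1)$ in $C^0$. With Lemma 2.2 we obtain
$$
E:=\mathcal N(\rho',m')+\operatorname{div}(R-Q_\ell+Z)=\dot d+o(1).
$$
The field $E$ has zero mean, because $\int m'$ is constant. Therefore $\dot d=o(1)$, and $E=o(1)$ in $C^0$.

Let $\mathcal R$ be the inverse divergence of Appendix A, and put $R_*=R-Q_\ell+Z-\mathcal RE$. This is a stress for $(\rho',m')$, and it satisfies (1.5) for large $V$. Where $\chi_3<1$, the tensor $R$ is also a stress for $(\rho',m')$, and $Q=0$. Thus $R'=\chi_3R_*+(1-\chi_3)R$ completes the proof of Proposition 1.3. $\square$

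## 3. Pressure Stage

We write $z=(t,x)$ for points of $\mathbb R^4$ and $y=(\tau,\xi)$ for the dual variable. Pointwise Hessians of convex functions are taken in Alexandrov's sense, see (A.4).

### 3.1. A Convex Displacement

**Lemma 3.1.** *Let $G\subset\mathbb R^4$ be bounded with $|G|>0$. Let $K,\Lambda>0$ and $B=[-K,K]\times\{|\xi|\le1\}$. There is a convex $\Theta:\mathbb R^4\to\mathbb R$ with $\partial\Theta\subset B$, such that $\Theta-\frac\Lambda2|x|^2$ is concave in $x$ and, at almost every point of $G$,*
$$
\Delta_x\Theta\ge\Lambda\qquad\text{or}\qquad\det\nabla^2\Theta\ge|B|/|G|.
$$

The variational argument adapts Gangbo's proof [G] of Brenier's theorem.

*Proof.* **A minimisation problem.** Let $D$ be a closed ball containing all points within distance $1/\Lambda$ of $G$. For $f\in C(D)$ set
$$
f^*(y)=\max_{z\in D}\big(z\cdot y-f(z)\big),\qquad\Theta_f(z)=\max_{y\in B}\Big(z\cdot y-f^*(y)-\frac{|\xi|^2}{2\Lambda}\Big),
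$$
$$
\mathcal F(f)=\frac1{|G|}\int_G\Theta_f+\frac1{|B|}\int_Bf^*.
$$
The functional $\mathcal F$ is continuous and invariant under adding constants. Replacing $f$ by $f^{**}(z)=\max_B(z\cdot y-f^*(y))$ does not change $f^*$ on $B$, so it does not change $\mathcal F$. The functions $f^{**}$ are equi-Lipschitz. By Arzelà–Ascoli there is a minimiser $f=f^{**}$, and this formula defines it on all of $\mathbb R^4$. Put $\Theta=\Theta_f$. It is convex, with $\partial\Theta\subset B$.

**The displacement.** We have
$$
y\in\partial\Theta(z)\iff y\in\partial f\big(z-(0,\xi/\Lambda)\big).\tag{3.1}
$$
Indeed, both sides say that $z-(0,\xi/\Lambda)$ is a subgradient at $y$ of $f^*$, extended by $+\infty$ outside $B$. By strict concavity of $-|\xi|^2$, all $y\in\partial\Theta(z)$ have the same $\xi$. Hence $Y(z)=z-(0,\xi/\Lambda)$ is a well-defined continuous map, and $Y(G)\subset D$.

By Young's inequality, every $g\in C(D)$ satisfies
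$$
\Theta_g(t,x)\le g(t,x')+\tfrac\Lambda2|x-x'|^2\qquad\text{for }(t,x')\in D.\tag{3.2}
$$
For $g=f$ this holds for all $x'\in\mathbb R^3$, and by (3.1) it is an equality at $(t,x')=Y(t,x)$. So $\Theta-\frac\Lambda2|x|^2$ is an infimum of affine functions of $x$, and is concave in $x$.

**First variation.** Let $\varphi\in C(D)$. By (3.2), $\Theta_{f+\epsilon\varphi}\le\Theta+\epsilon\,\varphi\circ Y$ on $G$. At each point of differentiability of $f^*$,
$$
(f+\epsilon\varphi)^*=f^*-\epsilon\,\varphi(\nabla f^*)+o(\epsilon),
$$
and the difference quotients are bounded by $\|\varphi\|_\infty$. Minimality, applied to $\pm\varphi$, gives
$$
\frac1{|G|}\int_G\varphi(Y(z))\,dz=\frac1{|B|}\int_B\varphi(\nabla f^*(y))\,dy.\tag{3.3}
$$

**The alternative.** Let $G_0$ be the set of $z\in G$ at which the expansion in (A.4) holds and $\Delta_x\Theta<\Lambda$. We claim that
$$
\partial f(Y(z))=\{\nabla\Theta(z)\}\qquad\text{for }z\in G_0.
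$$
The point $y=\nabla\Theta(z)$ belongs to this set by (3.1). If $y'$ also does, then so does $y+s(y'-y)$ for $0<s<1$. By (3.1) again,
$$
y+s(y'-y)\in\partial\Theta\big(z+s(0,\xi'-\xi)/\Lambda\big).
$$
Letting $s\to0$ gives $\Lambda(y'-y)=\nabla^2\Theta(z)(0,\xi'-\xi)$. Since $\Lambda$ is not an eigenvalue of $\nabla_x^2\Theta(z)$, we get $\xi'=\xi$, and then $y'=y$.

For compact $S\subset G_0$, the claim, (3.3) and the area formula give
$$
\frac{|B|}{|G|}|S|\le\big|\{y\in B:\nabla f^*(y)\in Y(S)\}\big|\le|\nabla\Theta(S)|\le\int_S\det\nabla^2\Theta.
$$
Thus $\det\nabla^2\Theta\ge|B|/|G|$ almost everywhere in $G_0$. $\square$

### 3.2. Proof of the Pressure Estimate

Let $G=\{\rho>\lambda\}\cap O'$, and assume $|G|>0$. Apply Lemma 3.1 with $K=\lambda^{1/6}$ and $\Lambda=K^2$. The mollifications $\Theta_\epsilon$ are convex, with $\nabla\Theta_\epsilon\in B$ and $\nabla_x^2\Theta_\epsilon\le\Lambda I$. The divergence theorem on a large spatial ball, together with $|\nabla_x\Theta_\epsilon|\le1$, gives
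$$
\int_O|\nabla_x^2\Theta_\epsilon|^2\le\Lambda\int_O\Delta_x\Theta_\epsilon\le CK^2.\tag{3.4}
$$

As in [S], consider
$$
A=\begin{pmatrix}\rho&\rho u^\top\\ \rho u&\rho u\otimes u+p(\rho)I\end{pmatrix}\ge0,\qquad\det A=\rho\,p(\rho)^3.
$$
Fix $\chi\in C_c^\infty(O;[0,1])$ equal to one on $O'$. Test the continuity equation with $\chi\partial_t\Theta_\epsilon$ and the momentum equation with $\chi\nabla_x\Theta_\epsilon$. The sum is
$$
\int\chi A:\nabla^2\Theta_\epsilon=-\int A\nabla\chi\cdot\nabla\Theta_\epsilon+\int\mathbb S(u):\nabla_x(\chi\nabla_x\Theta_\epsilon).
$$
By (3.4), the right side is at most $CK$. The integrand on the left is non-negative, so Fatou's lemma yields
$$
\int_GA:\nabla^2\Theta\le CK.\tag{3.5}
$$

Convexity and the arithmetic–geometric mean inequality give two lower bounds:
$$
A:\nabla^2\Theta\ge p(\rho)\Delta_x\Theta,\qquad A:\nabla^2\Theta\ge4\big(\rho\,p(\rho)^3\det\nabla^2\Theta\big)^{1/4}.
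$$
Write $\sigma=p(\lambda)|G|$, and note that $|B|\ge K$. Lemma 3.1 and (3.5) imply
$$
\min\big\{\sigma K^2,\ \sigma^{3/4}(\lambda K)^{1/4}\big\}\le CK.
$$
Hence $\sigma\le C/K$ or $\sigma\le CK\lambda^{-1/3}$. Both bounds equal $C\lambda^{-1/6}$. $\square$

## 4. Conclusion

### 4.1. Proof of the Main Theorem 1.1

By [FNP] we may assume $4/3<\gamma\le3/2$. We follow the compactness scheme of Lions and Feireisl, with Proposition 1.4 replacing each use of $\gamma>3/2$.

**Approximation.** Let
$$
p_n(\rho)=\rho^\gamma+\rho^2/n,\qquad\rho_{0,n}=\min\{\rho_0,n^{1/4}\},\qquad m_{0,n}=m_0\sqrt{\rho_{0,n}/\rho_0}.
$$
By (A.1) there are finite-energy weak solutions $(\rho_n,u_n)$ on $[0,n]$ with these pressures and data. Their initial energies tend to $\mathcal E(0)$.

The energy inequality and the equations give a diagonal subsequence such that, on every $[0,T]$,
$$
\rho_n\to\rho\ \text{ in }C_wL^\gamma,\qquad m_n\to m\ \text{ in }C_wL^{\frac{2\gamma}{\gamma+1}},\qquad u_n\rightharpoonup u\ \text{ in }L^2H_0^1.
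$$
The limit takes the initial datum, and (1.3) follows by lower semicontinuity. Bars will denote weak limits.

We use the following observation three times.

$(\ast)$ *Let $f_n$ have a common bounded support and be bounded in $L^\infty L^1\cap L^2L^s$, with $s>6/5$. If $f_n(t)\to f(t)$ in distributions for each $t$, then $f_n\to f$ in $L^2H^{-1}$.*

Indeed, for such supports $L^1\subset H^{-2}$ and $L^s\subset H^{-1}$ are compact embeddings. The first gives convergence in $L^2H^{-2}$, by dominated convergence. The second gives $\|f\|_{H^{-1}}\le\epsilon\|f\|_{L^s}+C_\epsilon\|f\|_{H^{-2}}$, which proves $(\ast)$.

Since $\gamma>6/5$, $(\ast)$ applies to $\rho_n$, and so $m=\rho u$.

**The convective term.** Fix $\beta<1/6$ with $q=\gamma+\beta>3/2$. We have $p_n(2\lambda)\le4p_n(\lambda)$, so summing (1.7) over dyadic $\lambda$ gives
$$
\int_{O'}p_n(\rho_n)\rho_n^\beta\le C(O')\qquad\text{for }O'\Subset(0,T)\times\Omega.\tag{4.1}
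$$
Locally, therefore, $\rho_n^\gamma$ is bounded in $L^{1+\beta/2}$ and $\rho_n^2/n\to0$ in that space. By Hölder's inequality,
$$
\|m_n\|_{L^s_x}\le\|\rho_n\|_{L^q_x}^{1/2}\|\sqrt{\rho_n}u_n\|_{L^2_x},\qquad s=\frac{2q}{q+1}>\frac65.
$$
Thus $\chi m_n$ is bounded in $L^3L^s$ for each $\chi\in C_c^\infty((0,T)\times\Omega)$. By $(\ast)$,
$$
\chi m_n\to\chi m\quad\text{in }L^2H^{-1}.\tag{4.2}
$$
It follows that $m_n\otimes u_n\rightharpoonup m\otimes u$ in $L^{1+\epsilon}_{loc}$ for some $\epsilon>0$. So the limit solves (1.1) with pressure $\overline{\rho^\gamma}$.

**The effective viscous flux.** Let $T_k(z)=kT(z/k)$, where $T$ is smooth and concave, $T(z)=z$ on $[0,1]$, and $T=2$ on $[3,\infty)$. Fix $k$ and put $b_n=T_k(\rho_n)$. By (1.2),
$$
\partial_tb_n+\operatorname{div}(b_nu_n)=h_n,
$$
with $h_n$ bounded in $L^2$. Hence $b_n\to b=\overline{T_k(\rho)}$ in $C_wL^l$ for all $l<\infty$. With $h_n\rightharpoonup h$, the limit satisfies $\partial_tb+\operatorname{div}(bu)=h$.

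On $\mathbb R^3$, let $\mathcal A=\nabla\Delta^{-1}$ and $\mathcal Q_{ij}=\partial_i\partial_j\Delta^{-1}$. We test the momentum equation with $\varphi_n=\chi\mathcal Ab_n$. This is allowed by the bounds above, because $\nabla\varphi_n\in L^\infty L^l$ for all $l<\infty$ and $\partial_t\varphi_n\in L^2L^6$. With $\nu=2\mu+\mu'>0$, we get
$$
\int\chi\big(p_n(\rho_n)-\nu\operatorname{div}u_n\big)b_n=\int u_n\cdot c_n-\int\chi m_n\cdot\mathcal Ah_n+\int g_n\cdot\mathcal Ab_n,\tag{4.3}
$$
where
$$
c_n=b_n\mathcal Q(\chi m_n)-(\mathcal Qb_n)\chi m_n.
$$
The field $g_n$ is a fixed linear combination of $m_n$, $m_n\otimes u_n$, $p_n(\rho_n)$ and $\nabla u_n$, with derivatives of $\chi$ as coefficients. The same identity holds for the limit equation.

Each term on the right of (4.3) converges to its counterpart:

- In the third, $g_n$ converges weakly and $\mathcal Ab_n$ converges uniformly on $\overline\Omega$.
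- In the second, we use (4.2) and the weak convergence of $\mathcal Ah_n$ in $L^2H^1_{loc}$.
- In the first, $c_n$ is supported in $\overline\Omega$ and bounded in $L^\infty L^1\cap L^2L^{s'}$ for $6/5<s'<s$. By (A.2) it converges in distributions at each time. By $(\ast)$ it converges in $L^2H^{-1}$.

We conclude that, almost everywhere in $(0,T)\times\Omega$,
$$
\nu\Big(\overline{T_k(\rho)\operatorname{div}u}-\overline{T_k(\rho)}\operatorname{div}u\Big)=\overline{\rho^\gamma T_k(\rho)}-\overline{\rho^\gamma}\;\overline{T_k(\rho)}\ge0.\tag{4.4}
$$
The sign comes from the monotonicity of $z^\gamma$ and $T_k$.

**Strong convergence of the density.** We have $|T_k(z)-T_k(z')|^{\gamma+1}\le(z^\gamma-z'^\gamma)(T_k(z)-T_k(z'))$. Moreover $\overline{\rho^\gamma}\ge\rho^\gamma$ and $\overline{T_k(\rho)}\le T_k(\rho)$. So, on every $O'\Subset(0,T)\times\Omega$, (4.4) gives
$$
\begin{aligned}
\limsup_n\int_{O'}|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}&\le\nu\lim_n\int_{O'}\big(T_k(\rho_n)-\overline{T_k(\rho)}\big)\operatorname{div}u_n\\
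&\le C\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^2(O')}.
\end{aligned}
$$
The constant is independent of $k$ and $O'$. Hence
$$
\sup_k\limsup_n\|T_k(\rho_n)-T_k(\rho)\|_{L^{\gamma+1}((0,T)\times\Omega)}<\infty.\tag{4.5}
$$

By (A.3), the limit satisfies (1.2). Subtract the identities in (A.3) for $\rho_n$ and for $\rho$, and use the sign in (4.4). This gives
$$
\int_\Omega\Big(\overline{L_k(\rho)}-L_k(\rho)\Big)(t)\le\int_0^t\!\!\int_\Omega\Big(T_k(\rho)-\overline{T_k(\rho)}\Big)\operatorname{div}u.
$$
As $k\to\infty$, the difference $T_k(\rho)-\overline{T_k(\rho)}$ tends to zero in $L^1$. It is bounded in $L^{\gamma+1}$ by (4.5), so it tends to zero in $L^2$.

Therefore $\overline{\rho\log\rho}=\rho\log\rho$, and strict convexity gives $\rho_n\to\rho$ in $L^1$. By (4.1), $\overline{\rho^\gamma}=\rho^\gamma$. $\square$

### 4.2. Proof of Theorem 1.2

Call a subsolution *admissible* if $R\ge cI$ for a constant $c>0$ and its total energy
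$$
\mathcal H(t)=\mathcal E(t)+\frac12\int\operatorname{tr}R\,dx+\int_0^t\mathcal D
$$
is bounded.

**Convergence of the scheme.** Let $(\rho_q,m_q,R_q)$ be admissible, starting from $q=1$. Apply Proposition 1.3 with $Q=\frac12\zeta_q(t)R_q$, where $\zeta_q\in C_c^\infty((0,\infty);[0,1])$ equals one on $[1/q,q]$.

The change in $\mathcal H$ tends to zero uniformly as $\eta\to0$. We cancel it by adding to $R'$ a time-dependent multiple of $I$. For small $\eta$, (1.5) shows that the resulting subsolution $(\rho_{q+1},m_{q+1},R_{q+1})$ is admissible and that
$$
\int\operatorname{tr}R_{q+1}\le\frac23\int\operatorname{tr}R_q\qquad\text{on }[1/q,q].
$$

Put $e_q=\sqrt{\rho_q}\,u_q$. By (1.4), $e_{q+1}-e_q\to0$ in $L^1$ as $\eta\to0$. Since $e_q$ is smooth, (1.6) gives, for small $\eta$,
$$
\|e_{q+1}-e_q\|_{L^2}^2=\|e_{q+1}\|_{L^2}^2-\|e_q\|_{L^2}^2-2\int e_q\cdot(e_{q+1}-e_q)\le\int\operatorname{tr}R_q.
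$$

Choose the values of $\eta$ with an arbitrarily small sum. Then $(\rho_q,u_q)$ converges in $L^{4/3}\times H^1$, uniformly in $t\ge0$. Locally uniformly in $t>0$, $e_q$ converges in $L^2$ and $R_q\to0$ in $L^1$. We can thus pass to the limit in (1.1) and (1.2).

The limit is a weak solution with the initial datum of the starting subsolution. It is as close to that subsolution as we wish in the sense of (1.4), and
$$
\mathcal E(t)+\int_0^t\mathcal D=\mathcal H(t)\qquad\text{for all }t>0.\tag{4.6}
$$

**Branching.** Suppose that two admissible subsolutions have the same $\mathcal H$ and agree on $[0,s]$, with $s>1$. Fix $s'\in(1,s)$. Using a time cut-off, split $Q$ into a common part supported in $(0,s)$ and a remainder supported in $(s',\infty)$. Treat the common part by the same perturbation for both, and treat the remainders separately. The new subsolutions agree on $[0,s']$. Repeating this at each step gives two solutions which agree on $[0,1]$.

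**Parts 1 and 2.** The first subsolution is $(1,0,\varepsilon'I)$, and its total energy is constant. The second has
$$
\rho=1,\qquad m=\big(\sigma(t)\sin2\pi x_2,\,0,\,0\big),\qquad R=-\mathcal R\mathcal N(\rho,m)+c(t)I.
$$
Here $0\ne\sigma\in C_c^\infty(2,3)$, and $c(t)$ is chosen to give the same total energy. For $\sigma$ small in $C^1$, this subsolution is admissible. It agrees with the first on $[0,2]$.

We obtain two solutions which agree on $[0,1]$. They are distinct if they are chosen close enough to their subsolutions. As in [DS], we take $t=1$ as the new initial time. By (4.6), both then satisfy (1.3) with equality. Taking $\varepsilon'$ and the values of $\eta$ small proves part 1.

Now let the solutions built on the second subsolution converge to it, again from time $1$. The limit does not solve (1.1), because $\dot\sigma+4\pi^2\mu\sigma\not\equiv0$. This proves part 2.

**Part 3.** Let $\bar\rho$ and $\bar m$ be the means of the datum. Take $\zeta,\sigma\in C_c^\infty[0,\infty)$ with $0\le\zeta\le1$, $\zeta=1$ near zero, $\sigma(0)=0$ and $\dot\sigma(0)=1$. Set
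$$
\rho=\bar\rho+\zeta(\rho_0-\bar\rho)-\sigma\operatorname{div}m_0,\qquad m=\bar m+\dot\sigma(m_0-\bar m)-\dot\zeta\,\nabla\Delta^{-1}(\rho_0-\bar\rho).
$$
This pair takes the datum, solves the continuity equation and is eventually constant. We have $\rho>0$ if $\sup|\sigma|$ is small. With $R=-\mathcal R\mathcal N(\rho,m)+CI$ and $C$ large, it is an admissible subsolution, and the scheme applies. $\square$

## Appendix A. Tools from Analysis

On $\mathbb T^3$ we use $\mathcal Rf=\nabla v+\nabla v^\top-(\operatorname{div}v)I$, where $\Delta v=f$ and $f$ has zero mean. This tensor is symmetric, and $\operatorname{div}\mathcal Rf=f$. The kernel of $\mathcal R$ is integrable, so $\mathcal R$ is bounded on $C^0$.

**(A.1) Existence with artificial pressure** ([F1]; [NS, Chapter 7]). Let $\Omega$ be a bounded $C^3$ domain and $p(\rho)=\rho^\gamma+\delta\rho^2$, with $1<\gamma\le2$ and $\delta>0$. Take $P(\rho)=\rho^\gamma/(\gamma-1)+\delta\rho^2$. Every datum of finite energy has a finite-energy weak solution on any bounded time interval.

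**(A.2) Commutators** ([FNP, Section 3]). Let $v_n\rightharpoonup v$ in $L^l(\mathbb R^3)$ and $w_n\rightharpoonup w$ in $L^{l'}(\mathbb R^3)$, with finite exponents and $1/l+1/l'<1$. Then $v_n\mathcal Q_{ij}w_n-w_n\mathcal Q_{ij}v_n\to v\mathcal Q_{ij}w-w\mathcal Q_{ij}v$ in distributions.

**(A.3) Renormalisation** ([F2, Chapter 6]; [FNP, Section 4]). Let $(\rho_n,u_n)$ satisfy the continuity equation and (1.2). Suppose that $\rho_n\to\rho$ in $C_wL^\gamma$ with $\gamma>6/5$, that $u_n\rightharpoonup u$ in $L^2H_0^1$, and that (4.5) holds. Then $(\rho,u)$ satisfies (1.2). Moreover, with $L_k(z)=z\int_1^zT_k(s)s^{-2}ds$, each of these renormalised solutions obeys
$$
\int_\Omega L_k(\rho(t))+\int_0^t\!\!\int_\Omega T_k(\rho)\operatorname{div}u=\int_\Omega L_k(\rho(0)).
$$

**(A.4) Alexandrov's theorem** ([V, Theorem 14.25]). If $\Theta$ is convex, then at almost every $z$ it is differentiable and
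$$
\sup_{y\in\partial\Theta(z+v)}\big|y-\nabla\Theta(z)-\nabla^2\Theta(z)v\big|=o(|v|).
$$
Here $\nabla^2\Theta$ is the density of the absolutely continuous part of the distributional Hessian. In particular, the Hessians of the mollifications of $\Theta$ converge to it almost everywhere.
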